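\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\PP{\mathbb P}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cB{\mathcal B}\def\cS{\mathcal S}
\def\sx{\mathsf x}\def\sy{\mathsf y}
\def\Pic{\operatorname{Pic}}\def\ord{\operatorname{ord}}

\begin{document}

\title{Brill--Noether strata of the Jacobian of a general curve\\ with given Newton polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Matsutani and Previato used Young diagrams to describe the vanishing of the $\sigma$-function on the Abel images of the symmetric products of a cyclic $C_{rs}$ curve. To say which diagrams occur on the whole Jacobian, and on loci of what dimension, is a Brill--Noether problem for curves on a toric surface. Larson and Vemulapalli solved that problem for the plane and for Hirzebruch surfaces. We solve it for the general complex curve with an arbitrary Newton polygon. The Picard variety is stratified by rulings, which are closed walks in an affine symmetric group. A stratum is non-empty if and only if its ruling is connected, and it is then smooth of codimension equal to the number of ascents of the walk. This gives the dimension of every variety of special divisors $W^k_d$. On a general $C_{rs}$ curve the diagrams that occur are exactly the simultaneous $(r,s)$-cores, each in codimension equal to its skew length.
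\end{abstract}

\noindent Key words: Brill--Noether theory, Newton polygon, ruling, $C_{rs}$ curve, sigma function.

\bigskip
\centerline{\textbf{Guide to Symbols}}
\[
\begin{array}{ll}
\Delta,\ g,\ P=P^+\sqcup P^- & \text{polygon, genus, points at infinity (Section 2)}\\
V,\ V^\circ & \text{logarithmic and holomorphic forms (\ref{forms})}\\
Z,\ B\subset\cB & \text{boundary data and marked polynomials (\ref{Z})}\\
I^\pm,\ \sx,\ \sy,\ <_m & \text{strands, their translations and orders (\ref{strands})}\\
\rho,\ c(\rho) & \text{ruling and its number of ascents (Definition \ref{ruling})}\\
J_\rho(C),\ Y_\rho & \text{stratum and universal stratum (Section 2)}\\
X_\rho,\ B_\rho & \text{space of matrices and its image (Sections 3, 4)}\\
U,\ U^\circ,\ A,\ \pi & \text{tangent spaces, abelian subvariety, projector (Section 4)}\\
\Lambda,\ \Theta_\Lambda & \text{Young diagram and its stratum (Section 6)}
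\end{array}
\]

\section{Introduction}

The vanishing of a theta function at a point of a Jacobian is governed by the special divisors of the curve. Matsutani and Previato \cite{MP} made this explicit for Klein's $\sigma$-function of a cyclic $C_{rs}$ curve, on the Abel images of the symmetric products. There the vanishing derivatives are read from truncations of one Young diagram. Building on Fay \cite{Fay}, Nakayashiki and Yori \cite{NY} and Nakayashiki \cite{Nak} extended the result, so that the behaviour of $\sigma$ at any point is now known in terms of the diagram of that point. These theorems do not say which diagrams occur or how large the corresponding loci are.

That question belongs to Brill--Noether theory, which studies the varieties
\[
W^k_d(C)=\{L\in\Pic^d(C)\mid h^0(L)\ge k+1\}.
\]
Their dimensions are known for a curve with general moduli \cite{GH} and for a general curve of given gonality \cite{Pf,JR}. In the second case the Picard variety is stratified by splitting types \cite{Lar,CPJ}, and the strata are governed by the affine symmetric group \cite{LLV}. A curve given by an equation $f(x,y)=0$ is usually far from general in either sense. For plane curves, Larson and Vemulapalli \cite{LV} proved the following.

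\begin{theorem}
Let $C$ be a general smooth complex plane curve of degree $n$ and genus $g$, projected to $\PP^1$ from a point not on $C$. Line bundles with direct image $\bigoplus\cO(e_i)$, $e_1\le\dots\le e_n$, exist if and only if $e_{i+1}-e_i\le1$ for all $i$. They then form a smooth variety of pure dimension $g-\#\{(i,j)\mid e_i-e_j\ge2\}$.
\end{theorem}

They also proved an analogue on Hirzebruch surfaces; see \cite{Vogt} for a survey. On other toric surfaces the gonality and Clifford index are known \cite{Kaw,CC}, and there are upper bounds in terms of Lazarsfeld--Mukai bundles \cite{GeK}. To our knowledge the dimensions of the $W^k_d$ have not been determined.

In this article we treat every Newton polygon $\Delta$. To a line bundle $L$ we attach a \emph{ruling} $\rho$, a closed walk of length $2\,\mathrm{Area}(\Delta)$ through affine permutations. It records the numbers $h^0(L(D))$ for certain divisors $D$ at infinity. Theorem \ref{main} states that $\rho$ occurs on the general curve with polygon $\Delta$ if and only if it is connected. Its stratum is then smooth, of codimension the number $c(\rho)$ of ascents of the walk. Consequently (Corollary \ref{Wkd})
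\[
\dim W^k_d(C)=\max\{\,g-c(\rho)\mid \rho\text{ connected},\ \deg\rho=d,\ h^0(\rho)\ge k+1\,\},
\]
and the right-hand side is a finite combinatorial problem.

For the general $C_{rs}$ curve, Theorem \ref{crs} gives all the Young diagrams of $\sigma$ and the dimensions of their strata. Table 1.1 shows the result for $(r,s)=(5,7)$, where there are $66$ strata.
\[
\begin{array}{c}
\text{Table 1.1}\\[2pt]
\begin{array}{l|ccccccccccccc}
\hline
\text{codimension}&0&1&2&3&4&5&6&7&8&9&10&11&12\\ \hline
\text{number of strata}&1&1&2&3&5&6&8&9&10&9&7&4&1\\ \hline
\end{array}
\end{array}
\]

Rulings come from Legendrian knot theory \cite{ChP}, and the associated decompositions of spaces of flags are due to Deodhar \cite{Deo} and to Shende, Treumann and Zaslow \cite{STZ}. Line bundles on curves with a given Newton polygon were parametrized by dimers and loop groups in \cite{GK,FM}. Graber, Hu and Zaslow \cite{GHZ} attach rulings on a torus to the sheaves mirror to spectral curves. Sections 2 and 3 are a self-contained version of these constructions.

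Our contribution concerns a fixed curve. As in \cite{LV}, the universal stratum is easy to parametrize, and the difficulty is to show that it dominates the space of curves. Larson and Vemulapalli do this by an induction on determinants. We argue differently. The family of curves carrying a given ruling is swept out by pencils, whose directions span its tangent space. If the family were a proper subvariety, its Jacobians would have a non-trivial abelian subvariety. The pencils force the projector onto that subvariety to be a combination of translations of the torus. These translations fix the stratum pointwise, and this gives a contradiction.

Section 2 defines the strata and Section 3 parametrizes them. Section 4 constructs the pencils and the abelian subvariety. The main theorem is proved in Section 5 and applied to $C_{rs}$ curves in Section 6.

\section{The curve with Newton polygon $\Delta$ and the rulings of its line bundles}

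We work over $\CC$ and write $T=(\CC^*)^2$ and $\chi^\mu=x^{\mu_1}y^{\mu_2}$. Let $\Delta$ be a two-dimensional lattice polygon with $g$ interior lattice points. After a monomial change of coordinates and a translation, $\Delta$ has no horizontal edge, its lowest vertex has height $0$, and its highest vertex is $(0,n)$.

Let $P$ be the set of primitive segments of $\partial\Delta$, and let $(a_p,b_p)$ be the primitive inner normal of $p\in P$. Split $P=P^+\sqcup P^-$ according to the sign of $a_p$. Then $\sum_{p\in P^\pm}a_p=\pm n$. Let $V$ be the span of the $\chi^\mu$ with $\mu\in\Delta$, $\mu\ne(0,n)$, and let $V^\circ$ be the span of the interior monomials.

Let $f\in y^n+V$ have Newton polygon $\Delta$. Its restriction to an edge is a monomial times $\prod(y^{a_p}x^{-b_p}-z_p)$, the product being over the segments $p$ of that edge. A \emph{marking} of $f$ is such a labelling $z=(z_p)$ of the roots. Comparing the vertex coefficients around $\partial\Delta$ shows that $z$ lies in
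\begin{equation}\label{Z}
Z=\Big\{z\in(\CC^*)^P\ \Big|\ \prod_{p\in P}(-z_p)=1\Big\}.
\end{equation}
The marked polynomials form the variety $\cB=Z\times V^\circ$. We call $z$ \emph{admissible} if the $z_p$ on each edge are distinct and $\prod_{p\in P'}(-z_p)\neq1$ for all $\emptyset\ne P'\subsetneq P$. A general $z\in Z$ is admissible. The relation (\ref{Z}) also holds for each factor of $f$, so \emph{$f$ is irreducible when $z$ is admissible}.

Let $B\subset\cB$ be the open set of \emph{nondegenerate} polynomials: the $z_p$ on each edge are distinct and $\{f=0\}\subset T$ is smooth. We recall the following from \cite{Kh}. For $f\in B$, the smooth completion $C$ of $\{f=0\}$ is irreducible of genus $g$. Its points at infinity are indexed by $P$. At $p$ the functions $x,y$ have orders $a_p,b_p$, and $y^{a_p}x^{-b_p}$ takes the value $z_p$. The map
\begin{equation}\label{forms}
u\longmapsto\omega_u=\frac{u}{yf_y}\,\frac{dx}{x}
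\end{equation}
identifies $T_fB=V$ with $H^0(K_C+P)$, and $V^\circ$ with $H^0(K_C)$.

\medskip
We now introduce the combinatorial data. Fix generic real numbers $\epsilon_p\in(0,1)$. The elements of $I^\pm=P^\pm\times\ZZ$ are called \emph{strands}. The strand $(p,\nu)$ is drawn as the graph of the function $t\mapsto(\nu+b_pt+\epsilon_p)/|a_p|$, in one plane for $I^+$ and in another for $I^-$. Put
\begin{equation}\label{strands}
\sx(p,\nu)=(p,\nu+a_p),\qquad \sy(p,\nu)=(p,\nu+b_p).
\end{equation}
Thus $\sx$ moves strands vertically by $\pm1$, and $\sy$ moves them horizontally by $-1$. Two strands are parallel if they come from the same edge, and otherwise cross once.

Modulo $\sx$, the strands of $p$ and $p'$ on the same side cross $|a_pb_{p'}-a_{p'}b_p|$ times for $0<t<1$. The sums of these numbers over $P^+$ and over $P^-$ are twice the areas of the two parts into which the chord from the lowest to the highest vertex cuts $\Delta$. By Pick's formula their total is
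\begin{equation}\label{N}
N=2\,\mathrm{Area}(\Delta)=2g+|P|-2 .
\end{equation}
List the $\sx$-orbits of crossings in order of time, breaking ties periodically. This gives total orders $<_m$ ($m\in\ZZ$) on $I^+$ and on $I^-$. The order $<_0$ is by height at $t=0$. The order $<_{m+1}$ arises from $<_m$ by exchanging two adjacent strands and their $\sx$-translates. Moreover $i<_{m+N}j$ if and only if $\sy i<_m\sy j$.

A \emph{matching} is a bijection $w:I^+\to I^-$ commuting with $\sx$; it is an affine permutation of period $n$. A pair $(i,j)$ in $I^+$ is \emph{special} at time $m$ if $i<_mj$ and $w(i)<_mw(j)$. We then also call $(w(i),w(j))$ special. There are finitely many special pairs modulo $\sx$.

\begin{definition}\label{ruling}
A \emph{ruling} is a sequence of matchings $\rho=(w_0,\dots,w_N)$ with $w_0\sy=\sy w_N$ such that each step from $m$ to $m+1$ is of one of three kinds.
\begin{enumerate}
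\item \emph{Descent}: the crossing strands form a special pair at time $m$, and $w_{m+1}=w_m$.
\item \emph{Ascent}: they do not form a special pair, and $w_{m+1}=w_m$.
\item \emph{Switch}: they do not form a special pair, and they exchange partners, as do their $\sx$-translates.
\end{enumerate}
The number of ascents is denoted by $c(\rho)$. The \emph{graph} of $\rho$ has vertex set $P$, and joins $p$ to $p'$ if some $w_m$ matches a strand of $p$ with a strand of $p'$. The ruling is \emph{connected} if its graph is. Let $h^0(\rho)$, resp.\ $h^1(\rho)$, be the number of pairs $w_0(p,\nu)=(p',\nu')$ with $\nu,\nu'\ge0$, resp.\ $\nu,\nu'<0$. Put $\deg\rho=g-1+h^0(\rho)-h^1(\rho)$.
\end{definition}

The number of special pairs modulo $\sx$ changes by $-1,+1,0$ in the three cases. So there are $c(\rho)$ descents and $N-2c(\rho)$ switches.

\medskip
Let $R=\CC[x^{\pm1}]$ and let $\cM$ be a free $R$-module of rank $n$. A \emph{pair of flags} for $<_m$ consists of two decreasing chains $F(i)$, $i\in I^+$, and $G(j)$, $j\in I^-$. Their members are the intersections of $\cM$ with lattices in $\cM\otimes\CC((x))$ and $\cM\otimes\CC((x^{-1}))$ respectively. The successive quotients have dimension one, and $F(\sx i)=xF(i)$, $G(\sx j)=xG(j)$.

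The Birkhoff decomposition \cite[Ch.~8]{PS} says that there is a unique matching $w$ for which $\cM$ has an \emph{adapted basis}. This is a $\CC$-basis $(e_i)_{i\in I^+}$ with $e_{\sx i}=xe_i$ and
\[
F(i)=\langle e_l\mid l\ge_m i\rangle,\qquad G(j)=\langle e_l\mid w(l)\ge_m j\rangle .
\]
We say that $e_i$ is attached to both strands $i$ and $w(i)$.

\begin{lemma}\label{cross}
Suppose the next crossing is between $i<_mi'$ in $I^+$. Consider the flags for $<_{m+1}$ that differ from $F$ precisely in the subspaces between the crossing strands. They are obtained by replacing $e_i$ with $e_i+\lambda e_{i'}$, $\lambda\in\CC$, and likewise for the $\sx$-translates.
\begin{enumerate}
\item If $(i,i')$ is special, the step is a descent. If it is not special and $\lambda=0$, the step is an ascent. In both cases the new basis is adapted to both the old and the new pair of flags.
\item Otherwise the step is a switch, and an adapted basis for the new pair is given by $e'_i=e_i+\lambda e_{i'}$, $e'_{i'}=e_i$, the other orbits being unchanged.
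\end{enumerate}
The same holds for crossings in $I^-$, with $F$ and $G$ exchanged.
\end{lemma}

\begin{proof}
The old and the new flag are given by two distinct lines in the subquotient with basis $e_i,e_{i'}$. The old line is $\CC e_{i'}$, so the new one is $\CC(e_i+\lambda e_{i'})$. For $\lambda\neq0$, the position of $e_i+\lambda e_{i'}$ in the flag $G$ is the smaller of $w(i)$ and $w(i')$. All the assertions follow.
\end{proof}

Let $f\in B$ and let $L$ be a line bundle on $C$. Put $\cM=H^0(C\setminus P,L)$ and
\[
F_m(i)=\{s\in\cM\mid (p,\ord_ps)\ge_m i\text{ for all }p\in P^+\},
\]
and define $G_m(j)$ in the same way from $P^-$. These are pairs of flags. Consecutive pairs are related as in Lemma \ref{cross}, and $yF_N(i)=F_0(\sy i)$, $yG_N(j)=G_0(\sy j)$. Their matchings therefore form a ruling, the \emph{ruling of $L$}.

There are divisors $D_m(i,j)$ supported on $P$, independent of $L$, such that for $D=D_m(i,j)$
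\begin{equation}\label{coh}
H^0(L(D))=F_m(i)\cap G_m(j),\qquad H^1(L(D))=\cM/(F_m(i)+G_m(j)).
\end{equation}
So the ruling $\rho$ of $L$ is equivalent to the list of the numbers $h^0(L(D_m(i,j)))$. The zero divisor is one of the $D_0(i,j)$, whence
\begin{equation}\label{h0}
h^0(L)=h^0(\rho),\qquad h^1(L)=h^1(\rho),\qquad \deg L=\deg\rho .
\end{equation}
Let $J_\rho(C)\subset\Pic(C)$ be the locus of line bundles with ruling $\rho$. Let $Y_\rho$ be the union of these loci in the relative Picard scheme over $B$. Both are locally closed, and we give them the reduced structure.

\begin{remark}\label{finite}
Suppose that $w_m$ matches a strand $i$ of $p$ with a strand $j$ of $p'$, and put $D=D_m(i,j)$. By (\ref{coh}), $H^0(L(D))\ne0$ and $H^1(L(D-p-p'))\neq0$. Hence $0\le\deg L+\deg D\le2g$. This leaves an explicit finite list of possible rulings in each degree. Since tensoring with $x^*\cO(1)$ permutes the strata, only finitely many strata need to be considered in all.
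\end{remark}

\begin{example}
The triangle with normals $(1,1),(1,-2),(-2,1)$ has $g=1$, $n=2$, $N=3$. There are four rulings in each degree. One has three switches, and each of the others has one step of each kind. The strata are three points of the elliptic curve and their complement.
\end{example}

\section{The spectral map}

Fix a ruling $\rho$, a free $R$-module $\cM$ of rank $n$, and a pair of flags $(F_0,G_0)$ with matching $w_0$.

\begin{definition}
A point of $X_\rho$ consists of pairs of flags $(F_m,G_m)$, $1\le m\le N$, and an $R$-linear automorphism $\Phi$ of $\cM$. The pair $(F_m,G_m)$ has matching $w_m$ and is obtained from the preceding pair as in Lemma \ref{cross}. The automorphism satisfies $\Phi F_N(i)=F_0(\sy i)$ and $\Phi G_N(j)=G_0(\sy j)$. The \emph{spectral polynomial} of the point is $f=\det(y-\Phi)$.
\end{definition}

Let $H_m$ be the group of $R$-linear automorphisms preserving $F_m$ and $G_m$. It is connected. Given an adapted basis at time $m$, let $E_{ij}$ be the $R$-linear map that sends $e_i$ to $e_j$ and kills the other $\sx$-orbits of the basis. The Lie algebra of $H_m$ is spanned by the $E_{ii}$ and by the $E_{ij}$ with $(i,j)$ special.

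The \emph{twist} of a point of $X_\rho$ by $\gamma\in H_m$ is the point obtained by applying $\gamma$ to all flags from time $m$ on, and replacing $\Phi$ with $\Phi\gamma^{-1}$.

\begin{lemma}\label{tower}
The variety $X_\rho$ is smooth and irreducible of dimension $N-c(\rho)+\dim H_0$. Its tangent spaces are spanned by the infinitesimal twists.
\end{lemma}

\begin{proof}
By Lemma \ref{cross}, the choices for $(F_{m+1},G_{m+1})$ form $\CC$, a point, or $\CC^*$, according as the step is a descent, an ascent or a switch. In each case $H_m$ acts transitively on these choices. The choices for $\Phi$ form a torsor under $H_N\cong H_0$, because $w_0\sy=\sy w_N$. Thus $X_\rho$ is a tower of bundles, and the twists at time $m$ are transitive on the fibres of the corresponding stage.
\end{proof}

At a crossing, the old and the new line are complementary in a plane. This identifies the graded line of each strand at time $m$ with its graded line at time $m+1$. Transport from time $0$ to time $N$, followed by $\Phi$, maps the graded line of $i$ at time $0$ to that of $\sy i$. We call this map $\kappa_i$.

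Now $\sy$ permutes cyclically the $|a_p|$ orbits of $\sx$ on the strands of $p$. So the $\kappa_i$, together with multiplication by $x$, define an action of $y^{a_p}x^{-b_p}$ on the graded lines of $p$. It is by a scalar, which we denote by $z_p$.

Twisting by $\gamma\in H_m$ multiplies $\kappa_i$ by $\gamma_i^{-1}$, where $\gamma_i$ is the eigenvalue of $\gamma$ on the graded line of $i$ at time $m$. Hence
\begin{equation}\label{twistz}
z_p\longmapsto z_p\prod_{i}\gamma_i^{\mp1}\quad(p\in P^\pm),\qquad\text{and}\qquad\gamma_{w_m(i)}=\gamma_i,
\end{equation}
where $i$ runs through the strands of $p$ modulo $\sx$.

\begin{lemma}\label{spectral}
At a point of $X_\rho$ where the $z_p$ on each edge are distinct, $f$ has Newton polygon $\Delta$ and marking $z$. If $f$ is also nondegenerate, then $\cM$, with $y$ acting by $\Phi$ and with its flags, comes from a unique line bundle on $C$.
\end{lemma}

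\begin{proof}
We argue at $x=0$; the argument at $x=\infty$ is the same. Extend the flags to all $m\in\ZZ$ by $\Phi F_{m+N}(i)=F_m(\sy i)$, and pass to $\hat\cM=\cM\otimes\CC((x))$.

We first find a topological basis $(\hat e_i)$, with $\hat e_{\sx i}=x\hat e_i$, that splits all the $F_m$. Start with a basis that splits $F_0$ and enlarge the interval of times alternately at its two ends. Each crossing requires a substitution $\hat e_i\mapsto\hat e_i+\lambda\hat e_{i'}$. Since two strands cross only once, $i'$ lies above $i$ throughout the interval already treated, and the substitution does not disturb the flags in it. For fixed $i$ the strands $i'$ that occur are distinct and above $i$ at time $0$. So the substitutions converge $x$-adically.

The vector $\Phi\hat e_i$ lies in $F_m(\sy i)$ for all $m$. Its expansion therefore involves only $\hat e_{\sy i}$ and the $\hat e_j$ with $j$ parallel to $\sy i$ and above it. Thus $\hat\cM$ is a direct sum of $\Phi$-stable summands, one for each edge in $P^+$.

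Fix such an edge, with normal $(a,b)$, and choose integers with $aa'+bb'=1$. On its summand put $\tau=x^{a'}\Phi^{b'}$ and $\zeta=\Phi^ax^{-b}$, so that
\[
x=\tau^a\zeta^{-b'},\qquad\Phi=\tau^b\zeta^{a'}.
\]
The $\hat e_{(p,\nu)}$ with $p$ on this edge and $\nu\ge0$ span a free $\CC[[\tau]]$-module. On it, $\zeta$ is triangular modulo $\tau$, with the distinct diagonal entries $z_p$. By Hensel's lemma the module is a sum of $\zeta$-stable rank one modules, with eigenvalues $z_p+O(\tau)$. The flag modulo $\tau$ is $\zeta$-stable, so it is split by this decomposition.

It follows that $\hat\cM=\bigoplus_{p\in P^+}\CC((\tau))$. On the summand of $p$, the operators $x$ and $\Phi$ are Laurent series of orders $a_p$ and $b_p$, and $\zeta$ has constant term $z_p$. The $F_m$ are the flags defined by the orders of vanishing. So the Puiseux roots of $f$ at $x=0$ and $x=\infty$ have the required leading terms, which determines the Newton polygon and the marking of the monic polynomial $f$.

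If $f$ is nondegenerate, $\cM$ is an invertible module over $R[y]/(f)$. The rank one lattices just found extend it over the points of $P$.
\end{proof}

Let $X_\rho^\circ\subset X_\rho$ be the open set where $(f,z)\in B$.

\begin{proposition}\label{universal}
The map $X^\circ_\rho\to Y_\rho$ is a principal bundle under $H_0/\CC^*$. If $Y_\rho$ is non-empty, it is smooth and irreducible of dimension $\dim B+g-c(\rho)$.
\end{proposition}

\begin{proof}
The construction of Lemma \ref{spectral} works in families and gives a morphism onto $Y_\rho$. Its fibres are the orbits of $H_0$ acting by conjugation. The stabilizers are $\operatorname{Aut}(L)=\CC^*$.

Over $Y_\rho$ the spaces (\ref{coh}) have constant dimension and form vector bundles. So adapted bases can be chosen locally, and they give local sections of the morphism. Therefore it is a principal bundle, and $Y_\rho$ is smooth and irreducible of dimension $N-c(\rho)+1$. Now use (\ref{N}) and $\dim B=g+|P|-1$.
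\end{proof}

\begin{lemma}\label{boundary}
If $P'$ is a component of the graph of $\rho$, then $\prod_{p\in P'}z_p$ is constant on $X_\rho$. If $\rho$ is connected, then $z$ maps $X_\rho$ onto $Z$.
\end{lemma}

\begin{proof}
By (\ref{twistz}) the product is unchanged by twists, so it is constant by Lemma \ref{tower}. If $p,p'$ are joined in the graph, twisting by the rescaling of one orbit of an adapted basis multiplies $z_p$ and $z_{p'}$ by arbitrary reciprocal numbers. It fixes the other coordinates. For connected $\rho$, the image of $z$ is therefore a coset of the torus $\{\prod z_p=1\}$. By Lemma \ref{spectral} this coset is $Z$.
\end{proof}

\section{Algebraic expression of the differential of the spectral map}

Throughout this section $\rho$ is connected.

Consider a point of $X_\rho^\circ$ and an adapted basis at time $m$. Let $e_i^*$ be the rational section of $K_C\otimes L^{-1}$ such that, for $s\in\cM$, the trace of $se_i^*$ along $x:C\to\PP^1$ is $s_i\,dx/x$. Here $s_i\in R$ is the coefficient of $e_i$ in $s$. Then $\sum_{p\in P^+}\operatorname{Res}_p(e_je_i^*)=\delta_{ij}$, so (\ref{coh}) and Serre duality give
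\begin{equation}\label{dual}
H^0\big(K_C\otimes L^{-1}(-D_m(i,j))\big)=\langle e_l^*\mid l<_mi,\ w_m(l)<_mj\rangle .
\end{equation}
Also $\sum_{i\bmod\sx}e_ie_i^*=dx/x$.

\begin{lemma}\label{lines}
Let $i=j$, or let $(i,j)$ be special at time $m$. At any point of $X_\rho$, the twist by $(1+tE_{ij})^{-1}$ changes $f$ into $f+tu$, with $u$ independent of $t$. On $X^\circ_\rho$ we have $\omega_u=-e_je_i^*$.
\end{lemma}

\begin{proof}
The perturbation $t\Phi E_{ij}$ has rank one, so the determinant is linear in $t$. Let $q\in C$ be a general point and $\mathrm{pr}_q$ the corresponding spectral projector of $\Phi$. Then $u(q)=-yf_y\operatorname{tr}(\mathrm{pr}_qE_{ij})$. By the definition of $e_i^*$, the form $\operatorname{tr}(\mathrm{pr}_qE_{ij})\,dx/x$ is $e_je_i^*$.
\end{proof}

We call these $u$ the \emph{Petri polynomials} of the point. By Lemma \ref{tower} they span the image of the differential of $X^\circ_\rho\to B$. The next lemma is Bertini's argument, applied to the pencils $f+tu$.

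\begin{lemma}\label{bertini}
The set $X_\rho^\circ$ is not empty.
\end{lemma}

\begin{proof}
By Lemma \ref{boundary}, $z$ is admissible at a general point of $X_\rho$. There $f$ is irreducible and has finitely many singular points in $T$. Suppose that it always has one. Choose a singular point $q$ holomorphically on a small open subset of $X_\rho$.

Along a twist as in Lemma \ref{lines}, $f+tu$ and its differential vanish at $q(t)$. Differentiating in $t$ gives $u(q(t))=0$, and so $f(q(t))=0$. If $u\ne0$, then $f$ does not divide $u\in V$, and these equations have finitely many solutions. If $u=0$, then $q(t)$ is a singular point of $f$. In both cases $q(t)$ is constant.

By Lemma \ref{tower}, $q$ is constant on the open subset. But twisting by a scalar rescales $y$, and so moves the finite singular set. This is a contradiction.
\end{proof}

Let $B_\rho\subset\cB$ be the closure of the image of $X^\circ_\rho$. It is irreducible, it dominates $Z$, and it is stable under the action of $T$ that rescales $x$ and $y$. By generic smoothness there is a smooth dense open set $B'\subset B_\rho\cap B$ over which $Y_\rho$ is smooth and surjective. We may also assume that $z$ is admissible on $B'$ and that $B'\to Z$ is a submersion. For $f\in B'$ put
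\[
U=T_fB'\subset V,\qquad U^\circ=U\cap V^\circ .
\]
For \emph{every} $L\in J_\rho(C)$, the Petri polynomials of $L$ span $U$. Moreover $B_\rho=\cB$ if and only if $U^\circ=V^\circ$.

\begin{lemma}\label{abelian}
For $f\in B'$, the annihilator of $U^\circ$ in $H^1(\cO_C)$ is the Lie algebra of an abelian subvariety $A\subset\Pic^0(C)$. The stratum $J_\rho(C)$ contains a dense open subset of a translate of $A$.
\end{lemma}

\begin{proof}
Consider the algebraic group of line bundles on $C$ with a trivialization of the fibre at each point of $P$. Its Lie algebra is $H^1(\cO_C(-P))=V^*$. Let $\tilde J$ be the preimage of $J_\rho(C)$ in this group; it is smooth.

Fix local parameters at the points of $P$. Let $i$ be a strand of $p$, matched at time $m$ with a strand of $p'$, and put $D=D_m(i,w_m(i))$. The vector $e_i\in H^0(L(D))$ is unique up to scalars and up to sections vanishing at $p$ and $p'$. So the ratio of its values at $p$ and $p'$ is a regular function on $\tilde J$. Letting $m$ and $i$ modulo $\sx$ vary, we obtain a morphism $\varphi$ from $\tilde J$ to a torus.

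Let $\lambda\in H^1(\cO_C(-P))$ be a first-order deformation. The obstruction to extending $e_i$, with its values at $p$ and $p'$ unchanged, is $\lambda e_i\in H^1(L(D-p-p'))$. By (\ref{dual}), it vanishes if and only if $\lambda(e_ie_l^*)=0$ for $l=i$ and for all special pairs $(l,i)$. By Lemma \ref{lines}, all these obstructions vanish if and only if $\lambda\in U^\perp$.

If $\lambda$ is tangent to $\tilde J$ and $d\varphi(\lambda)=0$, the obstructions vanish, because adapted bases exist locally on $\tilde J$. Conversely, suppose they vanish. Then the adapted bases extend to first order at all times, and so define a tangent vector to the fibre of $X^\circ_\rho$ over $f$. Hence $\lambda$ is tangent to $\tilde J$, and $d\varphi(\lambda)=0$.

Thus $\ker d\varphi=U^\perp$ at every point. A component of a fibre of $\varphi$ is therefore a smooth algebraic variety whose tangent spaces all equal $U^\perp$. Its closure is a coset of a connected algebraic subgroup with Lie algebra $U^\perp$. Take for $A$ the image of this subgroup in $\Pic^0(C)$.
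\end{proof}

Let $\pi\in\operatorname{End}(\Pic^0(C))\otimes\QQ$ be the symmetric idempotent with image $A$. On $V^\circ=H^0(K_C)$ it acts as the orthogonal projector with kernel $U^\circ$, for the $L^2$ product of forms.

The rational subspace $H_1(A,\QQ)\subset H_1(C,\QQ)$ varies continuously with $f\in B'$, so it is locally constant. Hence $\pi$ is an endomorphism of the variation of Hodge structure over $B'$. By \cite[4.4.3]{Del}, there is an integer $M>0$ such that $M\pi$ is an endomorphism of the relative Jacobian over $B'$.

\begin{lemma}\label{monomial}
The subspace $U^\circ\subset V^\circ$ does not depend on $f\in B'$. It is spanned by monomials, and $B_\rho+U^\circ=B_\rho$.
\end{lemma}

\begin{proof}
Let $u\ne0$ be a Petri polynomial at a point over $f$. The marked polynomial $f+tu$ lies in $B'$ for all $t$ outside a finite subset of $\PP^1$; we call the excluded values bad. Let $C_t$ be the curve of $f+tu$ and $\pi_t$ the projector, viewed as an operator on $V^\circ$. It is holomorphic in $t$.

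Embed $C$ in a smooth projective toric surface $S$ whose fan refines the normal fan of $\Delta$. Let $\tilde S$ be a resolution of $\{f+tu=0\}\subset S\times\PP^1$ that is an isomorphism over the good values of $t$. It is a rational surface. For $\eta\in V^\circ$, write $\omega_{\eta,t}$ for the form (\ref{forms}) on $C_t$. Since $t=-f/u$, we have
\[
\omega_{\eta,t}\wedge\frac{dt}{t}=\frac{\eta}{f}\,\frac{dx\wedge dy}{xy}.
\]
On $S$, the only pole of the right-hand side is a simple pole along $C$. As $C$ is smooth, no new poles appear on blowing up. So this form is holomorphic on $\tilde S$ away from the fibre $t=0$.

Now consider the $2$-form
\[
\Omega=(\omega_{\pi_t\eta,t}-\omega_{\pi_0\eta,t})\wedge\frac{dt}t .
\]
It is holomorphic over all good values of $t$, including $t=0$. Since $\pi_t$ is an orthogonal projector, $\|\omega_{\pi_t\eta,t}\|\le\|\omega_{\eta,t}\|$. Hence $\Omega$ is square integrable near the bad fibres, and extends holomorphically to $\tilde S$. A rational surface has no non-zero holomorphic $2$-form, so $\pi_t\eta=\pi_0\eta$.

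The Petri polynomials span $T_fB'$. So $\pi$ is constant on $B'$ as an operator on $V^\circ$, and so is its kernel $U^\circ$. This kernel is stable under $T$, hence spanned by monomials. Finally, the constant vector fields in $U^\circ$ are tangent to $B'$, so their flows preserve $B_\rho$.
\end{proof}

\section{Non-emptiness and dimension of $J_\rho$}

The following is our main result.

\begin{theorem}\label{main}
Let $\Delta$ be any two-dimensional lattice polygon, and let $C$ be the curve of a general polynomial with Newton polygon $\Delta$, with any marking. Then $J_\rho(C)$ is non-empty if and only if the ruling $\rho$ is connected. In that case $J_\rho(C)$ is smooth, of pure dimension
\[
g-c(\rho)=1+\tfrac12\big(\#\{\text{switches of }\rho\}-|P|\big).
\]
\end{theorem}

If $\rho$ is disconnected, Lemma \ref{boundary} shows that $Y_\rho$ lies over a proper closed subset of $Z$. If $\rho$ is connected and $B_\rho=\cB$, the assertion follows from Proposition \ref{universal}, Lemma \ref{bertini} and generic smoothness. By Remark \ref{finite}, one open set of curves serves for all $\rho$.

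It remains to exclude the following situation, which we assume in Lemmas \ref{half}--\ref{last}:
\begin{equation}\label{assume}
\rho\text{ is connected and }B_\rho\ne\cB .
\end{equation}
Fix $f\in B'$. Let $\cS$ be the set of interior lattice points $\mu$ with $\chi^\mu\in U^\circ$. By Lemma \ref{monomial} and (\ref{assume}), $\dim A=g-|\cS|>0$.

The first lemma is a case of the bound for abelian varieties contained in $W^0_d$; compare \cite{AH,DF}.

\begin{lemma}\label{half}
We have $2|\cS|\ge g+1$. In particular $\pi$ is not a scalar.
\end{lemma}

\begin{proof}
If $c(\rho)=0$, then $Y_\rho$ is open in the relative Picard scheme, contrary to (\ref{assume}). So there is a special pair $(i,j)$ at some time $m$. Put $D=D_m(j,w_m(j))$. For $L\in J_\rho(C)$, the sections $e_j$ of $L(D)$ and $e_i^*$ of $K_C\otimes L^{-1}(-D)$ are holomorphic, by (\ref{dual}). Their product lies in $U^\circ$.

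Thus $L(D)$ is represented by a subdivisor of the divisor of a non-zero form in $U^\circ$. Each form has finitely many subdivisors, so $\dim J_\rho(C)\le|\cS|-1$. Lemma \ref{abelian} now gives $g-|\cS|\le|\cS|-1$.
\end{proof}

Let $K'\subset\CC(C)$ be the subfield generated by the ratios of elements of $U$.

\begin{lemma}\label{kummer}
The extension $\CC(C)/K'$ is Galois. Its group $\Gamma$ acts trivially on the forms in $U$ and on $A$.
\end{lemma}

\begin{proof}
Let $L\in J_\rho(C)$. To a strand, at time $m$, associate the $K'$-line of rational sections of $L$ spanned by the basis vector attached to it. If $(i,j)$ is special, then $e_j/e_i=e_je_i^*/e_ie_i^*\in K'$. So this line does not depend on the adapted basis.

It does not depend on $m$ either. For ascents and descents this is Lemma \ref{cross}(1). At a switch, in the notation of Lemma \ref{cross}(2), we have $(e_i')^*=\lambda^{-1}e_{i'}^*$. Therefore
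\[
\frac{e_i'\,(e_i')^*}{e_{i'}e_{i'}^*}=1+\lambda^{-1}\frac{e_i}{e_{i'}}\in K',
\]
and the four vectors involved span the same $K'$-line. Switches in $I^-$ are treated in the same way.

Write $\ell(i)$ for the line of the strand $i$. Then $\ell(\sx i)=x\,\ell(i)$. Comparing the times $0$ and $N$ gives $\ell(\sy i)=y\,\ell(i)$. Since $\sy^{a_p}\sx^{-b_p}$ fixes the strands of $p$, we obtain
\[
y^{a_p}x^{-b_p}\in K'\qquad\text{for all }p\in P .
\]
The polygon has non-parallel edges, so $K'$ contains non-zero powers of $x$ and of $y$. Hence $\CC(C)=K'(x,y)$ is Galois over $K'$, and $\Gamma$ multiplies $x$ and $y$ by roots of unity. The group $\Gamma$ fixes $dx/x\in U$, so it fixes every form in $U$. It also fixes each $p\in P$, because $p$ is determined by $(a_p,b_p,z_p)$.

The lines of the strands of one point $p$ differ by monomials, and matched strands have the same line. Since $\rho$ is connected, all the $\ell(i)$ differ from one another by monomials. Fix one basis vector $e$ at time $0$. Then $e^{-1}\cM\subset\CC(C)$ has a basis of eigenfunctions of $\Gamma$, so it is a $\Gamma$-stable fractional ideal. It follows that the divisor of $e$ is $\Gamma$-invariant on $C\setminus P$, and hence on $C$.

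Thus $\Gamma$ fixes every $L\in J_\rho(C)$. By Lemma \ref{abelian}, it acts trivially on $A$.
\end{proof}

We shall show that $\pi$ is a combination of elements of $\Gamma$. The tool is the next lemma, which adapts the method used by Ciliberto and van der Geer \cite{CvdG} for hyperplane sections. Fix $p_0\in P$, and write $\equiv$ for linear equivalence modulo divisors supported on $P$.

\begin{lemma}\label{base}
Let $u_1,\dots,u_h\in V$. Suppose that $f_t=f+\sum t_lu_l$, with a marking that depends rationally on $t\in\CC^h$ and is the given one at $t=0$, lies in $B_\rho$. Suppose that $Q=\{f=u_1=\dots=u_h=0\}\subset T$ is finite, and let $q\in Q$. Then there are integers $n_{q'}$ such that
\[
M\pi(q-p_0)\equiv\sum_{q'\in Q}n_{q'}\,q'
\]
on the generic curve of the family, and on every member that lies in $B'$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the generic curve, over the field $\CC(t_1,\dots,t_h)$. The points of $P$ and $Q$ are rational points of $\mathcal C$, so $M\pi(q-p_0)\in\Pic(\mathcal C)$.

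The variety $\{f_t=0\}\subset(T\setminus Q)\times\CC^h$ is a bundle of affine spaces over $T\setminus\{u_1=\dots=u_h=0\}$. Its Picard group is therefore trivial. The same then holds for its generic fibre $\mathcal C\setminus(P\cup Q)$. So $\Pic(\mathcal C)$ is generated by $P$ and $Q$. The resulting relation specializes to the members in $B'$.
\end{proof}

\begin{lemma}\label{primitive}
Two points of $\cS$ differ by a primitive vector.
\end{lemma}

\begin{proof}
Suppose not. Order the interior lattice points $\mu_1,\dots,\mu_g$ by a linear function that is injective on $\ZZ^2$. Consecutive points differ by primitive vectors. So Lemma \ref{half} shows that $g$ is odd and $\cS=\{\mu_1,\mu_3,\dots,\mu_g\}$. Also $g\ge3$, because $|\cS|<g$.

Since $\mu_{2l+1}-\mu_{2l-1}$ is not primitive, $\mu_{2l}$ is the midpoint of these two points. Hence the points of $\cS$ are congruent modulo $2$. The midpoint of $\mu_{2l-1}$ and $\mu_{2l+3}$ is then a lattice point lying between them in the order, and it can only be $\mu_{2l+1}$. So all the interior points are collinear.

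Choose monomial coordinates $\xi,\eta$ in which the interior points are $(0,0),\dots,(g-1,0)$. The polygon lies between the heights $-1$ and $1$. Indeed, a lattice point of $\Delta$ at any other height would span with $(0,0)$ and $(1,0)$ a triangle containing an interior point off the line. So, up to a monomial factor,
\[
f=\alpha_1(\xi)\eta+\alpha_0(\xi)+\alpha_{-1}(\xi)\eta^{-1},\qquad U^\circ=\langle1,\xi^2,\dots,\xi^{g-1}\rangle .
\]
The curve is hyperelliptic, with involution $\iota$. The non-zero roots of $\delta=\alpha_0^2-4\alpha_1\alpha_{-1}$ are simple.

For general $q\in C$, apply Lemma \ref{base} to the single polynomial $\xi^2-\xi(q)^2$. Since $q+\iota q\equiv0$ for all $q$, we obtain
\[
M\pi(q-p_0)\sim\beta q+\beta'q'+D,
\]
where $\xi(q')=-\xi(q)$ and $D$ is supported on $P$. There are only countably many triples $(\beta,\beta',D)$. So one of them works along a whole component of the curve $\{(q,q')\mid\xi(q')=-\xi(q)\}$.

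If that curve were irreducible, we could replace $q'$ by $\iota q'$ in the relation. This would force $\beta'=0$, and $\pi$ would be a scalar. So the curve is reducible, which means that $\delta(-\xi)=\pm\delta(\xi)$.

This holds for all $f\in B'$. We may add a general constant $t$ to $\alpha_0$, which changes $\delta$ into $\delta+2t\alpha_0+t^2$. Hence $\alpha_0$ and $\alpha_1\alpha_{-1}$ are even functions of $\xi$.

Now take $z\in Z$ general. The non-zero roots of $\alpha_1\alpha_{-1}$ are numbers $z_p^{\pm1}$, and no two of them are opposite. So $\alpha_1$ and $\alpha_{-1}$ are monomials. All boundary coefficients are non-zero and $\alpha_0$ is even, so neither $(-1,0)$ nor $(g,0)$ lies in $\Delta$. Then $\Delta$ has only two boundary lattice points, which is absurd.
\end{proof}

\begin{lemma}\label{last}
There are integers $n_\sigma$ such that $M\pi=\sum_{\sigma\in\Gamma}n_\sigma\sigma$.
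\end{lemma}

\begin{proof}
By Lemma \ref{primitive}, $U^\circ$ contains monomials $\chi$ and $\xi\chi$, where $\xi$ is a primitive monomial. Choose finitely many Petri polynomials $u$ that span $U$, and a general point $q\in C$. Put
\[
u_0=(\xi-\xi(q))\chi,\qquad u_1=u-\frac{u(q)}{\chi(q)}\,\chi .
\]
Let $Q_0$ be the fibre of $\xi:C\to\PP^1$ through $q$. Let $Q_u\subset Q_0$ be the fibre of $(\xi,u/\chi)$ through $q$. The number $|Q_u|$ is the degree of $\CC(C)$ over $\CC(\xi,u/\chi)$, so it divides $|Q_0|$. By Lemma \ref{kummer}, $\bigcap_uQ_u=\Gamma q$.

By Lemmas \ref{lines} and \ref{monomial}, the family $f+t_0u_0+t_1u_1$ lies in $B_\rho$. We apply Lemma \ref{base} to it and then set $t_1=0$. This gives a divisor $n^u$, supported on $Q_u$, such that
\begin{equation}\label{nu}
M\pi(q-p_0)\equiv n^u
\end{equation}
on the generic curve of the pencil $f+t_0u_0$. This pencil does not depend on $u$.

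We claim that $n^u-n^{u'}$ is a multiple of the divisor $Q_0$. Off $P$, it is the divisor of a rational function on the generic curve of the pencil, that is, of an element of $\CC(x,y)$. Each irreducible factor of this element divides $u_0$ or some $f+cu_0$ with $c\in\CC$. The polynomial $\xi-\xi(q)$ is irreducible because $\xi$ is primitive. Each $f+cu_0$ is irreducible because it has the same admissible marking as $f$. On the generic curve, $f+cu_0=(c-t_0)u_0$. So the function is a constant, times a monomial, times a power of $\xi-\xi(q)$. This proves the claim.

Suppose that $Q_u$ and $Q_{u'}$ are both proper subsets of $Q_0$. Each contains $q$ and at most half of $Q_0$, so together they do not cover $Q_0$. Hence $n^u=n^{u'}$. It follows that (\ref{nu}) holds with a divisor supported on $\bigcap_uQ_u=\Gamma q$. This is also true, trivially, if all the $Q_u$ equal $Q_0$.

Setting $t_0=0$, we find on $C$ a relation
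\[
M\pi(q-p_0)\sim\sum_{\sigma\in\Gamma} n_\sigma\,\sigma q+D
\]
with $D$ supported on $P$. There are countably many choices of the $n_\sigma$ and $D$. One of them works for infinitely many $q$, and therefore for all $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (\ref{assume}). By Lemmas \ref{kummer} and \ref{last}, $M\pi$ acts by the same scalar $\sum n_\sigma$ on $A$ and on $U^\circ$. Both are non-zero. But $\pi$ is the identity on $A$ and zero on $U^\circ$. So (\ref{assume}) is impossible, and the theorem is proved.
\end{proof}

\begin{corollary}\label{Wkd}
Let $w(k,d)$ be the maximum of $g-c(\rho)$ over the connected rulings with $\deg\rho=d$ and $h^0(\rho)\ge k+1$. Put $w(k,d)=\dim\emptyset=-\infty$ if there is no such ruling.
\begin{enumerate}
\item For a general curve with Newton polygon $\Delta$, $\dim W^k_d(C)=w(k,d)$.
\item For every nondegenerate curve with Newton polygon $\Delta$, $\dim W^k_d(C)\ge w(k,d)$.
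\item Suppose that $\Delta$ is not a Minkowski sum of two lattice polytopes of positive dimension. Then for every nondegenerate curve, $W^k_d(C)\neq\emptyset$ if and only if $w(k,d)\ge0$. In particular, the gonality sequence depends only on $\Delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part 1 follows from the theorem and (\ref{h0}). Part 2 follows by semicontinuity, since the relative $W^k_d$ is proper over $B$.

For part 3, let $\rho$ be the ruling of a line bundle on a nondegenerate curve, and let $P'$ be a component of its graph. The product $\prod_{p\in P'}z_p$ is constant on $Y_\rho$ by Lemma \ref{boundary}, and $Y_\rho$ is stable under $T$. Hence $\sum_{p\in P'}(a_p,b_p)=0$. So the segments in $P'$ bound a Minkowski summand of $\Delta$, and $P'=P$. Thus $\rho$ is connected, and it also occurs on the general curve.
\end{proof}

\begin{remark}
We do not determine the irreducible components of the strata or their closure relations. We also leave open whether equality holds in part 2 for every nondegenerate curve.
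\end{remark}

\section{Strata of the Jacobian of the $C_{rs}$ curve}

Let $r,s\ge2$ be coprime. A $C_{rs}$ curve is the completion, by one point $\infty$, of a smooth affine curve
\begin{equation}\label{crseq}
f=y^r-x^s+\sum_{ri+sj<rs}\lambda_{ij}x^iy^j=0 .
\end{equation}
Its genus is $g=(r-1)(s-1)/2$, and there are $rs-g$ coefficients $\lambda_{ij}$. For $L\in\Pic^{g-1}(C)$ put
\[
\Sigma(L)=\{k\in\ZZ\mid h^0(L(k\infty))>h^0(L((k-1)\infty))\}.
\]
The Young diagram $\Lambda(L)$ has one box, of hook length $l-k$, for each pair $k<l$ with $k\in\Sigma(L)$ and $l\notin\Sigma(L)$. It determines $\Sigma(L)$, and every Young diagram $\Lambda$ corresponds in this way to a unique set $\Sigma$ with $\#\{k\in\Sigma\mid k\le0\}=\#\{l\notin\Sigma\mid l>0\}$.

The diagram $\Lambda(L)$ governs the vanishing of $\sigma$ at the corresponding point of the Jacobian \cite{Fay,Nak}. Its size is the order of vanishing along the tangent direction of the curve at $\infty$, and the length of its diagonal is the multiplicity. Up to conjugation, the truncated diagrams of \cite{MP} are those of the general points of the Abel images of the symmetric products. Let
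\[
\Theta_\Lambda=\{L\in\Pic^{g-1}(C)\mid\Lambda(L)=\Lambda\}.
\]

A diagram is an \emph{$(r,s)$-core} if it has no hook of length $r$ or $s$, that is, if $\Sigma+r\subset\Sigma$ and $\Sigma+s\subset\Sigma$. There are $\frac1{r+s}\binom{r+s}r$ such cores \cite{And}. Let $k_1,\dots,k_r$ be the least elements of $\Sigma$ in the residue classes modulo $r$. The \emph{skew length} \cite{AHJ} of the core is
\[
\operatorname{sl}(\Lambda)=\sum_{i=1}^r\#\big(\{k_i,k_i+1,\dots,k_i+s-1\}\setminus\Sigma\big).
\]

\begin{theorem}\label{crs}
On a general $C_{rs}$ curve, $\Theta_\Lambda$ is non-empty if and only if $\Lambda$ is an $(r,s)$-core. In that case $\Theta_\Lambda$ is smooth, of pure codimension $\operatorname{sl}(\Lambda)$.
\end{theorem}

\begin{proof}
Multiplication by $x$ and $y$ shows that the condition is necessary.

Let $\Lambda$ be a core. Let $\cM$ have basis $(e_k)_{k\in\Sigma}$, with $xe_k=e_{k+r}$. Let $X$ be the affine space of $\CC[x]$-linear maps $\Phi$ of $\cM$ such that $\Phi e_k-e_{k+s}$ is a combination of the $e_l$ with $l<k+s$. The polynomial $f=\det(y-\Phi)$ has the form (\ref{crseq}), and is irreducible because $r$ and $s$ are coprime.

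If $f$ is smooth, then $\cM=H^0(C\setminus\infty,L)$ for a unique $L\in\Theta_\Lambda$ whose filtration by pole order is the given one. Every pair $(C,L)$ with $\Lambda(L)=\Lambda$ arises in this way. As in Proposition \ref{universal}, the open part of $X$ where $f$ is smooth is a principal bundle over the universal stratum. Its group consists of the $\CC[x]$-linear maps $e_k\mapsto e_k+(\text{lower terms})$. So, if it is non-empty, the universal stratum is smooth and irreducible of dimension
\[
\sum_{i=1}^r\#\{l\in\Sigma\mid k_i\le l<k_i+s\}=rs-\operatorname{sl}(\Lambda)=(rs-g)+(g-\operatorname{sl}(\Lambda)).
\]

The argument of Lemma \ref{bertini} shows that it is non-empty. Indeed, $f$ is linear along each coordinate line of $X$, so a singular point of the general $f$ would be constant. But adding a scalar to $\Phi$ moves it.

It remains to show that the universal stratum dominates the space of curves. Take a pair $(C,L)$ in it. After a general translation of $x$ and $y$, the polynomial $f$ is nondegenerate for the triangle with vertices $(0,0),(s,0),(0,r)$. Use $(xy,y)$ as coordinates on $T$. Then $P^-=\{\infty\}$, so every ruling is connected. By Theorem \ref{main}, the ruling of $L$ occurs on the general curve with this triangle, which is a general $C_{rs}$ curve. All multiples of $\infty$ are among the divisors $D_0(i,j)$, so the ruling determines $\Lambda$. This proves dominance, and generic smoothness completes the proof.
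\end{proof}

\begin{remark}
The number $\operatorname{sl}(\Lambda)$ is also the \emph{dimension} of the cell indexed by $\Sigma$ in the compactified Jacobian of the singular curve $y^r=x^s$ \cite{Pio,GM}. By \cite{GM} and the bijectivity of the zeta map \cite{TW}, the number of strata of codimension $c$ equals the number of Young diagrams with $c$ boxes below the diagonal of an $r\times s$ rectangle. Table 1.1 counts in this way the diagrams contained in $(5,4,2,1)$.
\end{remark}

\end{document}
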